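\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ph}{\varphi}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tent}{t_{\mathrm{ent}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Ballistic relaxation of non-convex particle chains and gradient fields:\\
a two-scale hypocoercivity approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

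\begin{document}
\maketitle

\begin{abstract}
We determine, up to constants, the relaxation time of Langevin dynamics and of randomized
Hamiltonian Monte Carlo for a chain of $N$ particles with non-convex interactions. At every
temperature and every friction $\gamma$, the relative entropy decays on the time scale
$\gamma^{-1}+\gamma(N^2+\nu^2)$, where $\nu\ge0$ is the intensity of a mass-matrix penalization.
The constants do not depend on the stiffness of the fast bonds. With physical masses and
$\gamma=1/N$, the chain therefore relaxes in a time of order $N$, while estimates based on a lower
Hessian bound give $N^2$. The same law holds for non-convex gradient fields in any dimension at
high temperature.

The proof rests on a general criterion: inertia gives the full square-root speed-up when the
potential becomes convex after one step of coarse graining, with a Hessian comparable to the
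original one, and the discarded variables are fast. Finally, we remove convexity at all scales.
If the susceptibility is bounded uniformly in external fields and mass terms, the speed-up in
$L^2$ persists up to a subpolynomial factor.
\end{abstract}

\section{Introduction}

The subject of this paper is the time that a large thermostatted Hamiltonian system needs to reach
its canonical distribution. The question is whether inertia shortens this time when the
interactions are not convex, as is the rule in molecular simulation.

The cost of sampling by molecular dynamics is the ratio of the relaxation time to the time step.
Plech\'a\v{c} and Rousset \cite{PR} proposed to enlarge the time step by penalizing the mass matrix
in the directions of the fast degrees of freedom, which leaves the equilibrium law of the positions
unchanged. This is useful only if relaxation is not delayed. For a chain of $N$ particles with
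non-convex interactions they observed numerically that equilibrium is reached on the macroscopic
time scale, with or without a penalty of order $N$. Their analysis of the chain was restricted to
harmonic bonds. In microscopic units the macroscopic time is $N$, the time a sound wave needs to
cross the chain, while overdamped dynamics needs a time $N^2$. For harmonic bonds the gain is visible
mode by mode. For non-convex bonds there are no modes, and at the relevant friction $\gamma=1/N$
each particle moves almost deterministically for a time of order $N$.

Two lines of work bear on this problem.
\begin{description}
\item[{\rm(i)}] Quantitative hypocoercivity. For a convex potential with Poincar\'e constant
$\lambda$, Cao, Lu and Wang \cite{CLW} proved that Langevin dynamics relaxes in $L^2$ in a time
$\lambda^{-1/2}$ at the best friction; see also \cite{DMS,FLL,LW}. Lu \cite{Lu} obtained the
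analogue for the entropy, with further developments in \cite{LL2,MSWW}. If the Hessian is only
bounded below by $-K$, the bound of \cite{CLW} becomes $\sqrt{\lambda+K}/\lambda$. For a non-convex
chain $\lambda\asymp N^{-2}$ and $K\asymp1$, so the whole gain is lost.
\item[{\rm(ii)}] Coarse graining. Sharp logarithmic Sobolev inequalities for non-convex systems
follow by averaging out small scales \cite{GOVW,MO,BB}; they govern overdamped dynamics. Li and Lu
\cite{LL1} recently gave a kinetic criterion along the Polchinski flow and applied it to the lattice
sine-Gordon model at weak coupling. Related $L^2$ estimates for stochastic wave equations are in
\cite{BDL}.
\end{description}
A logarithmic Sobolev inequality and a Hessian bound are not enough for acceleration, as the
query lower bound of Zhou and Suzuki \cite{ZS} shows. To our knowledge, no bound $o(N^2)$ was known
for a chain with non-convex bonds at a fixed temperature.

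Our approach is to observe the position through a Gaussian noise which is drawn once and then
frozen. The observed position has the same velocity as the true one. Its equilibrium law is
$e^{-\bar V}=e^{-V}*\mathcal N(0,\Gamma)$, and we ask that, for some matrix $A$,
\begin{equation}\label{e:key}
\nabla^2V\le A,\qquad \nabla^2\bar V\ge\delta A .
\end{equation}
The force on the observed position differs from $-\nabla\bar V$ by the fluctuations of the hidden
variables. The point of \eqref{e:key} is that the convexity of $\bar V$ absorbs this error in every
direction, including the softest ones. We obtain the following results.
\begin{enumerate}
\item Under \eqref{e:key}, and if the hidden variables are fast, the entropy decays as fast as for
the harmonic system with Hessian $A$, at every friction (Theorem~\ref{t:crit}).
\item For non-convex chains at any temperature, the relaxation time is of the exact order
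$\gamma^{-1}+\gamma(N^2+\nu^2)$, uniformly in the stiffness of the fast bonds
(Theorem~\ref{t:chain}). Its minimum over $\gamma$ is of order $N+\nu$.
\item The same holds, with $N$ replaced by the side length, for non-convex gradient fields on
$\mathbb Z^d$ at high temperature (Theorem~\ref{t:field}).
\item For a general potential, a Brascamp--Lieb inequality can replace convexity, at the price of a
subpolynomial factor (Theorem~\ref{t:BL}).
\end{enumerate}

Section~\ref{s:form} fixes the notation and proves the lower bound. The criterion is derived in
Section~\ref{s:crit}. It combines the Wasserstein acceleration inequality of \cite{Lu} with the
two-scale point of view of \cite{GOVW}. It shares the use of a renormalized potential with
\cite{BB,LL1}, but it involves one scale only and requires nothing to be small. Chains are treated
in Section~\ref{s:chain}, fields in Section~\ref{s:field}, and general potentials in
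Section~\ref{s:BL}. Standard facts are collected in the appendices.

All results concern continuous time, Lipschitz forces and constant mass matrices. We do not treat
time discretization or nonlinear constraints. Our bonds are confining, so the particular test case
of \cite{PR}, a repulsive chain held by an exterior potential, is not covered either.

\section{Formulation}\label{s:form}

We consider the Hamiltonian $H(p,q)=\frac12p\cdot M^{-1}p+V(q)$ on $\R^n\times\R^n$, with a constant
positive definite matrix $M$. The inverse temperature is absorbed in $V$, and an additive constant
is chosen so that $\mu=e^{-V}dq$ is a probability measure. The canonical distribution is
$\pi=\mu\otimes\mathcal N(0,M)$. Throughout, $V$ is smooth and its derivatives of order at least
two are bounded. The bounds on derivatives of order three or more never enter the estimates.

\begin{Def}[Thermostatted dynamics]\label{d:dyn}
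The Langevin process with friction $\gamma>0$ is
\[
dq_t=M^{-1}p_t\,dt,\qquad dp_t=-\nabla V(q_t)\,dt-\gamma p_t\,dt+\sqrt{2\gamma}\,M^{1/2}dW_t .
\]
Randomized Hamiltonian Monte Carlo follows the Hamiltonian flow and resamples $p$ from
$\mathcal N(0,M)$ at the times of a Poisson process of rate $\gamma$.
\end{Def}

Every statement below holds for both processes. We write $f_t\pi$ for the law at time $t$, and
$\Ent(\cdot|\cdot)$ for the relative entropy.

\begin{Def}[Relaxation times]
The time $\tent$ is the infimum of the $t$ such that $\Ent(f_t\pi|\pi)\le\frac12\Ent(f_0\pi|\pi)$ for
all initial laws. The time $\trel$ is defined in the same way with $\|f_t-1\|^2_{L^2(\pi)}$ in place
of the entropy.
\end{Def}

By the Markov property, each quantity decays exponentially on its time scale. Linearizing at $f_0=1$
gives $\trel\le\tent$. For a positive definite matrix $A$ we set
\begin{equation}\label{e:Lambda}
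\lambda(A)=\text{smallest eigenvalue of }M^{-1}A,\qquad
\Lambda(A)=\frac1\gamma+\frac{\gamma}{\lambda(A)} .
\end{equation}
The minimum of $\Lambda(A)$ over $\gamma$ is $2\lambda(A)^{-1/2}$.

The substitution $(q,p)\mapsto(M^{1/2}q,M^{-1/2}p)$ turns $M$ into the identity and preserves the
form of all general hypotheses below. We use it in the proofs of this section and of
Sections~\ref{s:crit} and~\ref{s:BL}, and then write $\cG=\mathcal N(0,I)$.

\begin{Pro}[Lower bound]\label{p:lower}
If $\mu$ has finite moments and $\nabla^2V\le A$, then $\trel\ge\Lambda(A)/12$.
\end{Pro}
\begin{proof}
Let $\mathcal L$ be the generator. On centered functions, the semigroup has norm at most
$2^{-\lfloor t/T\rfloor/2}$ for any $T>\trel$. Integrating in time gives
$\Var_\pi(F)^{1/2}\le4\trel\|\mathcal LF\|_{L^2(\pi)}$ for smooth $F$ with derivatives of polynomial
growth. For $F=H$ we have $\Var_\pi F\ge n/2$ and $|\mathcal LF|\le\gamma\,||p|^2-n|$. Hence
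$1/\gamma\le8\trel$.

Next let $\theta$ be a unit eigenvector of $A$ for $\lambda=\lambda(A)$, and take
$F=\theta\cdot(\gamma q+p)$. Then $\mathcal LF=-\theta\cdot\nabla V$, and integration by parts gives
$\E_\mu(\theta\cdot\nabla V)^2=\E_\mu[\theta\cdot\nabla^2V\theta]\le\lambda$ and
$\Cov_\mu(\theta\cdot q,\theta\cdot\nabla V)=1$. So $\Var_\pi F\ge\gamma^2/\lambda$, and
$\gamma/\lambda\le4\trel$.
\end{proof}

\begin{Def}[Renormalized potential and fibres]\label{d:ren}
Given a positive definite matrix $\Gamma$, let $\bar\mu=e^{-\bar V}=\mu*\mathcal N(0,\Gamma)$ and
\[
\mu^\ph(dq)\propto\exp\Big(-V(q)-\tfrac12(q-\ph)\cdot\Gamma^{-1}(q-\ph)\Big)dq .
\]
If $q\sim\mu$ and $\zeta\sim\mathcal N(0,\Gamma)$ are independent, then $q+\zeta$ has law $\bar\mu$,
and the \emph{fibre} $\mu^\ph$ is the law of $q$ given $q+\zeta=\ph$.
\end{Def}

Differentiating twice gives
$\nabla^2\bar V=\Gamma^{-1}-\Gamma^{-1}\Cov_{\mu^\ph}(q)\,\Gamma^{-1}$. We say that a probability
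measure $\sigma$ satisfies LSI$(a)$ for the metric $G$ if
$\Ent(f\sigma|\sigma)\le\frac1{2a}\int f^{-1}\,\nabla f\cdot G^{-1}\nabla f\,d\sigma$ for all
smooth densities $f$. The default metric is the Euclidean one.

\section{The two-scale criterion}\label{s:crit}

In this section we assume that, for some positive definite $A$ and $\Gamma$, some $\omega>0$ and some
$\delta\in(0,1]$:
\begin{description}
\item[{\rm(H1)}] $-\omega^2M\le\nabla^2V\le A$;
\item[{\rm(H2)}] every fibre $\mu^\ph$ satisfies LSI$(\delta\omega^2)$ for the metric $M$;
\item[{\rm(H3)}] $\nabla^2\bar V\ge\delta A$.
\end{description}
Thus $\omega$ is the frequency associated with the non-convexity, and the fibres are required to
relax at a comparable rate. By (H3), $\bar\mu$ and $\mu$ have Gaussian tails.

We take $M=I$. By Appendix~\ref{a:reg} it suffices to consider regular solutions, for which all the
fields below are smooth enough and grow at most linearly. Let $\zeta\sim\mathcal N(0,\Gamma)$ be
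independent of the process and put $\ph_t=q_t+\zeta$. Let $\varrho_t$ and $\bar\varrho_t$ be the laws
of $q_t$ and $\ph_t$, and $\varrho_t^\ph$ the law of $q_t$ given $\ph_t=\ph$. The chain rule splits
$\cE=\Ent(f_t\pi|\pi)$ into three nonnegative parts,
\begin{equation}\label{e:split}
\cE=\cE_p+\cE_c+\bar\cE,\qquad \Ent(\varrho_t|\mu)=\cE_c+\bar\cE,
\end{equation}
where
\[
\cE_p=\E\Ent\big(\mathrm{law}(p_t|q_t)\,\big|\,\cG\big),\qquad
\cE_c=\int\Ent(\varrho_t^\ph|\mu^\ph)\,\bar\varrho_t(d\ph),\qquad
\bar\cE=\Ent(\bar\varrho_t|\bar\mu).
\]
The thermostat dissipates the first part:
\begin{equation}\label{e:diss}
\cE'\le-\gamma\cE_p .
\end{equation}
For the Langevin process this is the Gaussian logarithmic Sobolev inequality in $p$. For the other
process it follows from $\cE'=\gamma\int(g-f_t)\log(f_t/g)\,d\pi$, with $g=\int f_t\,d\cG$, and
Jensen's inequality.

We will control the other two parts by $\cE_p$. The tool is the following lemma. For $\Gamma=0$ it is,
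in substance, the acceleration inequality of Lu \cite{Lu}, called the kinetic evolution variational
inequality in \cite{LL2}. We need it for the observed position, which is not Markovian.

\begin{Lem}[Acceleration of the observed position]\label{l:acc}
Fix $t>0$ and a probability measure $\sigma$ with $\Ent(\sigma|\bar\mu)<\infty$. Let
$\cT(x)=x-X(x)$ be the optimal transport map from $\bar\varrho_t$ to $\sigma$, and let
$F(x)=\E[\nabla V(q_t)\,|\,\ph_t=x]$. There is a $C^2$ function
$w(t')\ge\frac12W_2^2(\bar\varrho_{t'},\sigma)$, with equality at $t'=t$, such that at time $t$
\begin{equation}\label{e:acc}
w''+\gamma w'\le2\cE_p-\Ent(\bar\varrho_t|\bar\mu)+\Ent(\sigma|\bar\mu)
+\int\big[\bar V(x)-\bar V(x-X)-X\cdot F\big]\,\bar\varrho_t(dx).
\end{equation}
The same holds for $\Gamma=0$, that is, with $\varrho_t,\mu,V,\nabla V$ in place of
$\bar\varrho_t,\bar\mu,\bar V,F$.
\end{Lem}
\begin{proof}
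Let $u$ and $\Sigma$ be the conditional mean and covariance of $p_t$ given $\ph_t$. Since
$\dot\ph_t=p_t$, differentiating $\E\psi(\ph_t)$ and $\E[p_t\psi(\ph_t)]$ for test functions $\psi$
gives
\[
\partial_t\bar\varrho+\dv(\bar\varrho u)=0,\qquad
a:=\partial_tu+(u\cdot\nabla)u=-F-\gamma u-\bar\varrho^{-1}\dv(\bar\varrho\,\Sigma).
\]
The flow $\Phi_{t'}$ of $u$, started from the identity at time $t$, maps $\bar\varrho_t$ to
$\bar\varrho_{t'}$. Set $w(t')=\frac12\int|\Phi_{t'}-\cT|^2d\bar\varrho_t$. This function has the
required touching property. At time $t$ we have $w'=\int X\cdot u\,d\bar\varrho$ and
$w''=\int(|u|^2+X\cdot a)\,d\bar\varrho$, so
\begin{equation}\label{e:acc1}
w''+\gamma w'=\int\big(|u|^2-X\cdot F\big)\,d\bar\varrho-\int X\cdot\dv(\bar\varrho\,\Sigma)\,dx .
\end{equation}
By (F4) of Appendix~\ref{a:facts}, the distributional derivative of $\cT$ dominates its pointwise
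derivative $\nabla\cT>0$. For a smooth, compactly supported cutoff $\psi\ge0$ this gives
\begin{align*}
-\int X\cdot\dv(\psi\bar\varrho\,\Sigma)\,dx
&\le\int\psi\,\tr\big(\Sigma(I-\nabla\cT)\big)\,d\bar\varrho\\
&\le\int\psi\,\big(\tr\Sigma-n-\log\det\Sigma-\log\det\nabla\cT\big)\,d\bar\varrho ,
\end{align*}
where we used $\log\det(\Sigma\nabla\cT)\le\tr(\Sigma\nabla\cT)-n$.

Among laws with given mean and covariance, the Gaussian has the least entropy relative to $\cG$.
Also, the law of $p_t$ given $\ph_t$ is a mixture of its laws given $q_t$. Hence
\[
\int\big(|u|^2+\tr\Sigma-n-\log\det\Sigma\big)\,d\bar\varrho\le2\cE_p .
\]
By the Jacobian equation $\bar\varrho=\sigma(\cT)\det\nabla\cT$, the function $\log\det\nabla\cT$ is
$\bar\varrho$-integrable, and
\[
-\int\log\det\nabla\cT\,d\bar\varrho
=-\Ent(\bar\varrho|\bar\mu)+\Ent(\sigma|\bar\mu)+\int\big[\bar V-\bar V(\cT)\big]\,d\bar\varrho .
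\]
Since $X\in L^2(\bar\varrho)$ and $\bar\varrho^{-1}\dv(\bar\varrho\Sigma)$ grows at most linearly, we
can let $\psi\uparrow1$ with $\|\nabla\psi\|_\infty\to0$. Inserting these bounds in \eqref{e:acc1}
proves the lemma.
\end{proof}

In the next two propositions, the differential inequalities hold in the sense of distributions. They
follow from the corresponding inequalities for touching functions; see Appendix~\ref{a:reg}.

\begin{Pro}[Coarse scale]\label{p:coarse}
The function $w_1=\frac12W_2^2(\bar\varrho_t,\bar\mu)$ satisfies
\[
0\le w_1\le\frac{\cE}{\delta\lambda(A)},\qquad
w_1''+\gamma w_1'\le2\cE_p+\delta^{-1}\cE_c-\bar\cE .
\]
\end{Pro}
\begin{proof}
The first bound is Talagrand's inequality, which holds by (H3). For the second, we estimate the force
$F$. For any $\theta\in\R^n$, (H1) gives
$-\theta\cdot\nabla V(q)\le V(q)-V(q+\theta)+\frac12\theta\cdot A\theta$. Translating $q$ by $\theta$
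in the integral, we get
\[
\log\int e^{-\theta\cdot\nabla V}d\mu^x\le\tfrac12\theta\cdot A\theta+\bar V(x)-\bar V(x+\theta)
\le\tfrac12\theta\cdot A\theta-\theta\cdot\nabla\bar V(x),
\]
where the last step uses the convexity of $\bar V$. Now apply the entropy inequality
$\int\phi\,d\varrho^x_t\le\Ent(\varrho^x_t|\mu^x)+\log\int e^\phi d\mu^x$ to
$\phi=-\theta\cdot\nabla V$, with $\theta=\delta X(x)$. This yields
\[
-X\cdot F\le\delta^{-1}\Ent(\varrho_t^x|\mu^x)+\tfrac\delta2X\cdot AX-X\cdot\nabla\bar V .
\]
On the other hand, (H3) gives
\[
\bar V(x)-\bar V(x-X)\le X\cdot\nabla\bar V-\tfrac\delta2X\cdot AX .
\]
The terms in $X$ cancel in the sum. So the integral in \eqref{e:acc} is at most $\delta^{-1}\cE_c$,
and we conclude by taking $\sigma=\bar\mu$.
\end{proof}

At the fine scale the potential is not convex, and we cannot transport all the way to equilibrium. We
transport instead to the result of one proximal step, in the sense of \cite{JKO}, of length
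$\omega^{-2}$.

\begin{Pro}[Fine scale]\label{p:fine}
The function $w_0=\min_\sigma\big\{\frac12W_2^2(\varrho_t,\sigma)+\omega^{-2}\Ent(\sigma|\mu)\big\}$
satisfies
\[
0\le w_0\le\omega^{-2}\cE,\qquad w_0''+\gamma w_0'\le2\cE_p-\tfrac\delta3\,\cE_c .
\]
\end{Pro}
\begin{proof}
The minimum is attained, because both terms are weakly lower semicontinuous and the sublevel sets of
the entropy are compact. The choice $\sigma=\varrho_t$ gives the first bound.

Apply Lemma~\ref{l:acc} with $\Gamma=0$ and with the minimizer $\sigma$ at time $t$. The function
$w+\omega^{-2}\Ent(\sigma|\mu)$ touches $w_0$ from above at $t$. By (H1), the integral in
\eqref{e:acc} is at most $\frac12\omega^2W_2^2(\varrho_t,\sigma)$. Therefore
\begin{equation}\label{e:fine1}
w''+\gamma w'\le2\cE_p-\Ent(\varrho_t|\mu)+\omega^2w_0 .
\end{equation}
It remains to bound $w_0$ by a good competitor. For each $\ph$, let $\sigma^\ph$ be obtained from
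$\varrho_t^\ph$ by running the overdamped Langevin diffusion of $\mu^\ph$ for the time $\omega^{-2}$.
Write $h=\Ent(\varrho_t^\ph|\mu^\ph)$ and $\tilde h=\Ent(\sigma^\ph|\mu^\ph)$. By (H2) and (F3),
$\tilde h\le e^{-2\delta}h$ and $\omega^2W_2^2(\varrho_t^\ph,\sigma^\ph)\le h-\tilde h$. Hence
\[
\tilde h+\tfrac12\omega^2W_2^2(\varrho^\ph_t,\sigma^\ph)\le\tfrac12(1+e^{-2\delta})\,h
\le(1-\tfrac\delta3)\,h .
\]
Let $\tilde\sigma=\int\sigma^\ph\,\bar\varrho_t(d\ph)$. Marginalization decreases relative entropy, so
$\Ent(\tilde\sigma|\mu)\le\bar\cE+\int\tilde h\,d\bar\varrho_t$. Mixing the couplings gives
$W_2^2(\varrho_t,\tilde\sigma)\le\int W_2^2(\varrho_t^\ph,\sigma^\ph)\,d\bar\varrho_t$. Thus
$\omega^2w_0\le\bar\cE+(1-\frac\delta3)\cE_c$. Insert this and \eqref{e:split} in \eqref{e:fine1}.
\end{proof}

\begin{The}[Two-scale criterion]\label{t:crit}
Under {\rm(H1)--(H3)}, for every $\gamma>0$,
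\[
\frac{\Lambda(A)}{12}\le\trel\le\tent\le\frac{90}{\delta^2}\Big(\Lambda(A)+\frac{\gamma}{\omega^2}\Big).
\]
\end{The}
\begin{proof}
The lower bound is Proposition~\ref{p:lower}. For the upper bound, put $w=w_1+6\delta^{-2}w_0$,
$b=15\delta^{-2}$ and $\Theta=(\delta\lambda(A))^{-1}+6(\delta\omega)^{-2}$. The two propositions and
\eqref{e:split} give
\[
0\le w\le\Theta\,\cE(0),\qquad w''+\gamma w'\le b\,\cE_p-\cE .
\]
Let $T=6(b/\gamma+\gamma\Theta)$, so that $T^2\ge144\,\Theta$. We test the differential inequality
against $\vartheta(t)=16(t/T)^2(1-t/T)^2$ on $[0,T]$. This function vanishes with its derivative at
both ends, and
\[
0\le\vartheta\le1,\qquad\int\vartheta\ge\frac T2,\qquad\int(\vartheta')_+=1,\qquad
\int(\vartheta'')_-\le\frac7T .
\]
By \eqref{e:diss}, $\cE$ is non-increasing and $\int_0^T\cE_p\le\cE(0)/\gamma$. Hence
\[
\frac T2\,\cE(T)\le b\int_0^T\cE_p+\int_0^T(\gamma\vartheta'-\vartheta'')\,w
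\le\Big(\frac b\gamma+\gamma\Theta+\frac{7\Theta}T\Big)\cE(0).
\]
It follows that $\cE(T)\le(\frac13+\frac{14}{144})\,\cE(0)\le\frac12\cE(0)$.
\end{proof}

\section{The particle chain}\label{s:chain}

We now check the criterion for chains. The argument is local, so it applies at no extra cost to
networks assembled from chains.

\subsection{The model}\label{s:model}
Fix integers $K\ge2$ and $m\ge1$. Take a finite graph with degrees at most $K$, in which every
connected component contains a pinned vertex. Each vertex carries a position $q_x\in\R^m$, with
$q_x=0$ if $x$ is pinned. Each bond $e=(x,x')$ has a parameter $\epsilon_e\in(0,1]$. It is called
\emph{soft} if $\epsilon_e=1$ and \emph{stiff} otherwise. The potential is
\[
V(q)=\sum_ev_e\big(\xi_e(q)\big),\qquad\xi_e(q)=\frac{q_{x'}-q_x}{\epsilon_e}.
\]
The functions $v_e$ may differ from bond to bond. We assume that they split into smooth parts as
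follows:
\begin{equation}\label{e:V}
v_e=v_e^c+v_e^b,\qquad\|\nabla^2v_e\|\le K,\qquad\nabla^2v_e^c\ge K^{-1}I,\qquad
v_e^b=0\ \text{ if $e$ is stiff}.
\end{equation}
Nonzero boundary values can be absorbed by translating the $v_e$.

Define the harmonic matrix $B$ by $\theta\cdot B\theta=\sum_e|\xi_e(\theta)|^2$, and let $B_0$ be the
same sum over the soft bonds only. Note that $B_0\le2K\,I$. We allow any mass matrix which satisfies,
for some $\nu\ge0$,
\begin{equation}\label{e:M}
K^{-1}(I+\nu^2B_0)\le M\le K\big(I+(1+\nu^2)B\big).
\end{equation}
The case $\nu=0$ contains the physical masses, equal or not, and a penalty of order $1/\epsilon_e$ on
the stiff bonds. The matrix $M=I+\nu^2B$ is the penalized mass matrix of \cite{PR} for the degrees of
freedom $\xi_e$. As these are linear, the Fixman correction is constant. With this $M$, the Langevin
process of Definition~\ref{d:dyn} is the penalized dynamics of \cite{PR} with dissipation
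proportional to the masses.

\begin{Lem}[Reduction to a static estimate]\label{l:red}
Assume \eqref{e:V} and \eqref{e:M}, and that some $\theta\ne0$ has $\xi_e(\theta)=0$ on all stiff
bonds. Suppose that, for some $\Gamma$ and some $c_0>0$, we have $\nabla^2\bar V\ge c_0B$ and all
fibres satisfy {\rm LSI}$(c_0)$ for the metric $I+B$. Then, with $C=C(K,c_0)$,
\begin{equation}\label{e:main}
C^{-1}\Lambda(B)\le\trel\le\tent\le C\Lambda(B)\qquad\text{for all }\gamma>0 .
\end{equation}
\end{Lem}
\begin{proof}
Take $A=KB$ and $\omega^2=2K^3/(1+\nu^2)$. We have
$(1+\nu^2)B_0\le2K(I+\nu^2B_0)\le2K^2M$, that is, $KB_0\le\omega^2M$. Since
$-KB_0\le\nabla^2V\le KB$, (H1) holds. Since $M\le K(1+\nu^2)(I+B)$, (H2) and (H3) hold with
$\delta=\min\{1,c_0/(2K^4)\}$. The given $\theta$ satisfies
$\theta\cdot A\theta=K\theta\cdot B_0\theta$, so $\lambda(A)\le\omega^2$. Now apply
Theorem~\ref{t:crit}.
\end{proof}

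\subsection{Convexity after coarse graining}
In the rest of this section we assume
\begin{equation}\label{e:bdd}
|v_e^b|\le K\quad\text{for all }e .
\end{equation}
Since $K$ is arbitrary, this allows any temperature and wells separated by barriers of any height.

A \emph{strand} is a path whose inner vertices have degree two and are not pinned. Orient the bonds of
a strand $\alpha$ along the path, and choose a soft bond $e_*$ in it. Let $r_\alpha$ be the end-to-end
vector and $y_\alpha=(\xi_e)_{e\ne e_*}$. The energy of the strand is $V_\alpha(r_\alpha,y_\alpha)$,
where
\[
V_\alpha(r,y)=\sum_{e\ne e_*}v_e(y_e)+v_{e_*}\Big(r-\sum_{e\ne e_*}\epsilon_ey_e\Big).
\]
The next lemma is a version of the local Cram\'er theorem of \cite{GOVW,MO}. We need it in an arbitrary
inhomogeneous field $h$.

\begin{Lem}[Free energy of a strand]\label{l:cramer}
There are $\ell_0\ge2$ and $c>0$, depending only on $K$ and $m$, with the following property. If a
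strand has at least $\ell_0$ soft bonds and at most $\ell$ bonds, then for every $h$ the function
$\Psi_h(r)=-\log\int e^{-V_\alpha(r,y)+h\cdot y}\,dy$ satisfies $\nabla^2\Psi_h\ge(c/\ell)\,I$.
\end{Lem}
\begin{proof}
Put $h_{e_*}=0$, and let the $x_e$ be independent with densities proportional to
$e^{-v_e(x)+h_e\cdot x}$. Up to a constant factor, $e^{-\Psi_h}$ is the density of
$S=\sum_e\epsilon_ex_e$.

We first record bounds which hold for all values of the $h_e$. By (F1), the centered moments of $x_e$
are bounded in terms of $K$ and $m$. The Fisher information matrix of $x_e$ is
$\E\nabla^2v_e(x_e)\le KI$, so $\Cov(x_e)\ge K^{-1}I$ by the Cram\'er--Rao inequality. Write
$\E e^{ik\cdot x_e}=\rho e^{i\phi}$ with $\rho\ge0$. Integration by parts and the Cauchy--Schwarz
inequality give
\[
|k|^2\rho^2=|k|^2\big(\E\cos(k\cdot x_e-\phi)\big)^2\le K\,\E\sin^2(k\cdot x_e-\phi)\le K(1-\rho^2).
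\]
Thus $\rho^2\le(1+|k|^2/K)^{-1}$.

Fix $r$. Replacing each $h_e$, including $h_{e_*}$, by $h_e+\epsilon_e\tau$ changes the logarithm of
the density of $S$ by an affine function. The logarithmic Laplace transform of $S$ is uniformly
convex, so we can choose $\tau\in\R^m$ with $\E S=r$. Let $n_*=\sum_e\epsilon_e^2\in[\ell_0,\ell]$.
The covariance matrix $\Sigma$ of $S$ is comparable to $n_*I$. Since
$1+\epsilon^2a\ge(1+a)^{\epsilon^2}$ for $a\ge0$ and $\epsilon\le1$, the characteristic function of
$Z=\Sigma^{-1/2}(S-r)$ satisfies, for $n_*\ge m+3$,
\[
|\E e^{ik\cdot Z}|\le\Big(1+\frac{c|k|^2}{n_*}\Big)^{-n_*/2}
\le\Big(1+\frac{c|k|^2}{m+3}\Big)^{-(m+3)/2}.
\]
The last function is integrable against $1+|k|^2$. The third-moment Lyapunov ratio of $S$ is at most
$Cn_*^{-1/2}$. So along any sequence of data with $n_*\to\infty$, the characteristic function tends to
$e^{-|k|^2/2}$. By Fourier inversion and dominated convergence, the density of $Z$ and its first two
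derivatives at $0$ tend to those of the standard Gaussian. Hence, if $\ell_0$ is large enough,
$\nabla^2\Psi_h(r)\ge\frac12\Sigma^{-1}\ge(c/\ell)I$.
\end{proof}

\begin{Pro}[Convexity of the renormalized potential]\label{p:convex}
Assume \eqref{e:V} and \eqref{e:bdd}. Suppose that the bonds are partitioned into strands, each with at
least $\ell_0$ soft bonds and at most $\ell$ bonds. Then there is a matrix $\Gamma$ such that
$\nabla^2\bar V\ge c_0B$ and all fibres satisfy {\rm LSI}$(c_0)$ for the metric $I+B$, with
$c_0=c_0(K,m,\ell)>0$.
\end{Pro}
\begin{proof}
Constants in this proof depend only on $K,m,\ell$. Let $Q$ collect the positions of the unpinned
endpoints of the strands. Then $z=(Q,(y_\alpha))$ is a linear coordinate system, $r_\alpha$ is a linear
function of $Q$, and
\begin{equation}\label{e:norms}
\sum_\alpha|r_\alpha(Q)|^2\le2K|Q|^2,\qquad
q\cdot Bq\asymp\sum_\alpha\big(|r_\alpha|^2+|y_\alpha|^2\big),\qquad
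q\cdot(I+B)q\asymp|z|^2 .
\end{equation}
We work in these coordinates and take $\Gamma=sI$, with a large constant $s$ to be fixed.

\emph{Step 1: one strand.} Let
\[
U_\alpha(r,\eta)=-\log\int e^{-V_\alpha(r,y)-|y-\eta|^2/(2s)}\,dy,
\]
and let $\sigma$ be the probability measure in $y$ proportional to the integrand. Its potential is the
sum of a function with Hessian at least $K^{-1}I$ and a function bounded by $K\ell$. By (F1), $\sigma$
satisfies LSI$(c)$, uniformly in $r,\eta,s$. The second derivative of $U_\alpha$ in a direction $(a,b)$
is
\begin{equation}\label{e:hessU}
\E_\sigma\big[a\cdot\nabla_r^2V_\alpha\,a\big]+\frac{|b|^2}s
-\Var_\sigma\Big(\phi-\frac{b\cdot y}s\Big),\qquad\phi=a\cdot\nabla_rV_\alpha .
\end{equation}
Here $|a\cdot\nabla^2_rV_\alpha\,a|\le K|a|^2$, and $\phi$ is $C|a|$-Lipschitz in $y$.

Let $y_0=\E_\sigma y$ and $\sigma_0\propto e^{|y-y_0|^2/(2s)}\sigma$. Then
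$\sigma_0\propto e^{-V_\alpha(r,y)+h\cdot y}dy$ with $h=(\eta-y_0)/s$. Since $y$ has dimension at most
$m\ell$, Gaussian concentration gives $\|d\sigma_0/d\sigma-1\|_{L^2(\sigma)}\le C/s$ for $s\ge C$. It
also gives $\|\phi-\E_\sigma\phi\|_{L^4(\sigma)}\le C|a|$. So replacing $\sigma$ by $\sigma_0$ changes
\[
\E_\sigma[a\cdot\nabla_r^2V_\alpha\,a]-\Var_\sigma\phi
\]
by at most $C|a|^2/s$. After this replacement the expression equals $a\cdot\nabla^2\Psi_h(r)\,a$, which
is at least $c|a|^2$ by Lemma~\ref{l:cramer}. We bound the other terms of the variance in
\eqref{e:hessU} by the Poincar\'e inequality for $\sigma$. Altogether, \eqref{e:hessU} is at least
\begin{equation}\label{e:hessU2}
\Big(c-\frac Cs\Big)|a|^2+\frac{|b|^2}s-\frac{C|a||b|}s-\frac{C|b|^2}{s^2}
\ \ge\ \frac c2|a|^2+\frac{|b|^2}{2s},
\end{equation}
once $s$ is large enough. We fix such an $s$.

\emph{Step 2: the whole system.} Write $\ph=(\ph_Q,(\ph_\alpha))$. Integrating out the $y_\alpha$ gives
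$e^{-\bar V(\ph)}\propto\int e^{-U(Q,\ph)}dQ$, with
\[
U(Q,\ph)=\frac{|Q-\ph_Q|^2}{2s}+\sum_\alpha U_\alpha\big(r_\alpha(Q),\ph_\alpha\big).
\]
By \eqref{e:hessU2}, the second derivative of $U$ in a direction $(\theta,\psi)$ is at least
\begin{equation}\label{e:hessU3}
\frac{|\theta-\psi_Q|^2}s+\sum_\alpha\Big(\frac c2|r_\alpha(\theta)|^2+\frac{|\psi_\alpha|^2}{2s}\Big).
\end{equation}
Writing $r_\alpha(\psi_Q)=r_\alpha(\theta)+r_\alpha(\psi_Q-\theta)$ and using \eqref{e:norms}, we see that
\eqref{e:hessU3} is at least $c_0\,\psi\cdot B\psi$. So $U-\frac{c_0}2\ph\cdot B\ph$ is jointly convex.
By Pr\'ekopa's theorem, $\bar V-\frac{c_0}2\ph\cdot B\ph$ is convex.

\emph{Step 3: the fibres.} Under $\mu^\ph$, the marginal of $Q$ has the potential $U(\cdot,\ph)$. Its
Hessian is at least $I/s$, by \eqref{e:hessU3} with $\psi=0$. Given $Q$, the $y_\alpha$ are independent
and their laws satisfy LSI$(c)$. The Hessian of $V$ in the coordinates $z$ is bounded by $C$. By (F2),
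$\mu^\ph$ satisfies LSI$(c)$ for the metric $|z|^2$, which is equivalent to $I+B$.
\end{proof}

\subsection{Relaxation uniformly in size, stiffness and penalty}

\begin{The}[Non-convex chains and networks]\label{t:chain}
Assume \eqref{e:V}, \eqref{e:M} and \eqref{e:bdd}.
\begin{description}
\item[{\rm(i)}] Consider a chain of $N\ge K\ell_0$ bonds, pinned at one or both ends, in which any $K$
consecutive bonds include a soft one. There is $C=C(K,m)$ such that, for all $\gamma>0$, all
$\nu\ge0$ and all values of the $\epsilon_e$,
\[
\frac1C\Big(\frac1\gamma+\gamma(N^2+\nu^2)\Big)\le\trel\le\tent
\le C\Big(\frac1\gamma+\gamma(N^2+\nu^2)\Big).
\]
\item[{\rm(ii)}] For every network made of strands as in Proposition~\ref{p:convex}, the estimate
\eqref{e:main} holds with $C=C(K,m,\ell)$.
\end{description}
\end{The}
\begin{proof}
Translating the vertices which lie between two successive soft bonds of a strand changes no stiff bond.
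So (ii) follows from Lemma~\ref{l:red} and Proposition~\ref{p:convex}.

For (i), cut the chain into strands of between $K\ell_0$ and $2K\ell_0$ bonds. It remains to show that
$1/\lambda(B)\asymp N^2+\nu^2$. The upper bound follows from \eqref{e:M} and
$|\theta|^2\le N^2\,\theta\cdot B\theta$. For the lower bound, let $k\ge N/(4K)$ be the integer part of
half the number of soft bonds. Let $\theta$ increase by a fixed unit vector across each of the first $k$
soft bonds, decrease by it across each of the next $k$, and be constant across all other bonds. Then
$\theta\cdot B\theta=\theta\cdot B_0\theta=2k$ and $|\theta|^2\ge k^3/3$. By \eqref{e:M},
$1/\lambda(B)\ge K^{-1}(k^2/6+\nu^2)$.
\end{proof}

\begin{Rem}
\begin{description}
\item[{\rm(i)}] For $\nu\le N$ and $\gamma=1/N$, the theorem gives
$\cE(t)\le2e^{-ct/N}\cE(0)$. By Pinsker's inequality, any initial law whose entropy is polynomial in
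$N$ comes within distance $\varepsilon$ of $\pi$ in total variation in a time
$O(N\log(N/\varepsilon))$. This includes the equilibrium at another temperature or tension.
\item[{\rm(ii)}] For $M=I+\nu^2B$, the eigenvalues of $M^{-1}\nabla^2V$ are bounded by $K/\nu^2$ in
absolute value, whatever the $\epsilon_e$. The theorem shows that this removal of high frequencies
changes the relaxation time only by a bounded factor as long as $\nu\le N$. Beyond that point, the best
relaxation time grows in proportion to $\nu$. So the scale $\nu\asymp N$ used in \cite{PR} is the
largest one that does not delay equilibration.
\item[{\rm(iii)}] The soft bonds may be double wells with quadratic growth. They may also be springs of
nonzero rest length in $\R^3$, with $v(r)=k(|r|-1)^2$ smoothed near $r=0$.
\end{description}
\end{Rem}

\section{Gradient fields at high temperature}\label{s:field}

On $\mathbb Z^d$ with $d\ge2$, non-convex bonds can produce phase coexistence \cite{BK}, so some
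restriction is to be expected. We assume that $\nabla v_e^b$ is small, and drop \eqref{e:bdd}. The
Hessian of $v_e$ may still be as negative as $-K$. That such a perturbation is averaged out at high
temperature is an idea of Cotar, Deuschel and M\"uller \cite{CDM}.

\begin{The}[Non-convex gradient fields]\label{t:field}
There is $\eta_0=\eta_0(K,m)>0$ with the following property. On any graph as in
Section~\ref{s:model}, assume \eqref{e:V} and \eqref{e:M}, that all bonds are soft, and that
$|\nabla v_e^b|\le\eta_0$. Then \eqref{e:main} holds with $C=C(K,m)$. In particular, on a cube of side
$L$ in $\mathbb Z^d$ with pinned boundary,
\[
\trel\asymp\tent\asymp\gamma^{-1}+\gamma(L^2+\nu^2).
\]
\end{The}
\begin{proof}
We check the hypotheses of Lemma~\ref{l:red} with $\Gamma=sI$ and $s=1/(4K^2)$. The potential $U$ of a
fibre satisfies $2K^2I\le\nabla^2U\le6K^2I$, because $B\le2KI$. So the fibres satisfy the required
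logarithmic Sobolev inequality by (F1).

Let $\E$ denote expectation under a fibre, and $\partial$ any coordinate derivative. For
$F\in C_c^\infty$, integration by parts gives
$\E[(\partial U)^2F^2]=\E[\partial^2U\,F^2]+2\E[\partial U\,F\,\partial F]$. Hence
\begin{equation}\label{e:hardy}
\E[(\partial U)^2F^2]\le12K^2\,\E F^2+4\,\E(\partial F)^2 .
\end{equation}
Let $u\in C_c^\infty$ and $F_e=\xi_e(\nabla u)\in\R^m$. Bochner's identity (F5) and \eqref{e:V} give
\[
\E(\nabla^*\nabla u)^2\ge\E|\nabla^2u|^2+\frac1s\,\E|\nabla u|^2
+\sum_e\E\Big[\frac{|F_e|^2}K+F_e\cdot\nabla^2v_e^b\,F_e\Big].
\]
Bonds with two pinned endpoints do not contribute. For any other bond, choose an unpinned endpoint $x$
and integrate by parts in $q_x$, so as to remove one derivative from $v_e^b$. Using \eqref{e:hardy}, we
obtain
\[
\big|\E[F_e\cdot\nabla^2v_e^b\,F_e]\big|
\le C\eta_0\,\E\big[|F_e|^2|\nabla_{q_x}U|+|F_e|\,|\nabla_{q_x}F_e|\big]
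\le C\eta_0\,\E\big[|F_e|^2+|\nabla_{q_x}F_e|^2\big].
\]
The sum of $|\nabla_{q_x}F_e|^2$ over the bonds is at most $4K|\nabla^2u|^2$. So for $\eta_0$ small
enough,
\[
\E(\nabla^*\nabla u)^2\ge\E[\nabla u\cdot G\nabla u],\qquad G=\frac B{2K}+\frac Is .
\]
For a smooth function $f$ it follows that
\[
\E[f\,\nabla^*\nabla u]=\E[\nabla f\cdot\nabla u]
\le\E[\nabla f\cdot G^{-1}\nabla f]^{1/2}\,\|\nabla^*\nabla u\|_{L^2}.
\]
The functions $\nabla^*\nabla u$ are dense among centered functions, by (F5). Therefore
$\Var f\le\E[\nabla f\cdot G^{-1}\nabla f]$, and in particular $\Cov(q)\le G^{-1}$. We conclude that
\[
\nabla^2\bar V\ge\frac Is-\frac{G^{-1}}{s^2}=\frac B{2K}\Big(I+\frac{sB}{2K}\Big)^{-1}\ge\frac B{4K},
\]
and Lemma~\ref{l:red} applies. On the cube, $M\asymp I+\nu^2B$ and the smallest eigenvalue of $B$ is of
order $L^{-2}$.
\end{proof}

\begin{Rem}
Let $v=v^c+v^b$ satisfy \eqref{e:V}, with $\nabla v^b$ bounded. At inverse temperature $\beta$,
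rescaling $(q,p)$ by $\sqrt\beta$ replaces $v$ by $\beta v(\cdot/\sqrt\beta)$ and leaves the time scale
unchanged. This preserves \eqref{e:V} and multiplies $\|\nabla v^b\|_\infty$ by $\sqrt\beta$. So the
theorem applies to every such $v$ when $\beta$ is small enough.
\end{Rem}

\section{Bounded susceptibility}\label{s:BL}

In this section $V$ is a general potential, and no renormalized potential is assumed to be convex. Let
$\mu^{s,\ph}$ be the fibres for $\Gamma=sM^{-1}$. They describe the system with an added mass term
$M/s$, in an arbitrary external field. We assume that, for some positive definite $A$ and some
$\chi\ge1$,
\begin{equation}\label{e:BL}
-A\le\nabla^2V\le A,\qquad
\Var_{\mu^{s,\ph}}(f)\le\chi\int\nabla f\cdot\Big(A+\frac Ms\Big)^{-1}\nabla f\,d\mu^{s,\ph}
\end{equation}
for all $s>0$, all $\ph$ and all smooth $f$. If $\nabla^2V\ge A/\chi$, the second condition is the
Brascamp--Lieb inequality. Remark~\ref{r:susc} below shows that it also follows from a bound on the
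susceptibility. Let $\kappa$ be the ratio of the largest to the smallest eigenvalue of $M^{-1}A$.

\begin{The}[Acceleration without convexity]\label{t:BL}
Under \eqref{e:BL}, for every $\gamma>0$ and every integer $k\ge1$,
\[
\frac{\Lambda(A)}{12}\le\trel\le128\,\chi^3\,(15\chi^2)^k\,\kappa^{1/k}\,\Lambda(A).
\]
In particular $\trel\le\Lambda(A)\exp\big(C_\chi\sqrt{\log2\kappa}\big)$, where $C_\chi$ depends only on
$\chi$.
\end{The}
\begin{proof}
Take $M=I$, and write $\lambda\le\lambda_+$ for the extreme eigenvalues of $A$ and $\Lambda=\Lambda(A)$.
Letting $s\to\infty$ in \eqref{e:BL} shows that $\mu$ has a Poincar\'e inequality with constant
$\chi/\lambda$. So $\mu$ has finite moments, and the lower bound is Proposition~\ref{p:lower}.

For the upper bound, let $f$ be a regular solution minus its mean, scaled so that
$\|f_0\|_{L^2(\pi)}=1$. Define
\[
g=\int f\,d\cG,\qquad j=\int pf\,d\cG,\qquad S=\int(p\otimes p-I)f\,d\cG,\qquad
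D=\|f-g\|^2_{L^2(\pi)} .
\]
Below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$, and $\nabla^*$ is the adjoint of
$\nabla$. Bessel's inequality gives $\|j\|^2+\frac12\|S\|^2\le D$. The equation for $f$ gives
\begin{equation}\label{e:mom}
\partial_tg=\nabla^*j,\qquad\partial_tj=-\nabla g+\nabla^*S-\gamma j,\qquad
\frac d{dt}\|f\|^2_{L^2(\pi)}\le-2\gamma D .
\end{equation}
Time integrals are taken over a fixed interval $[0,T]$. Thus $\int D\le1/(2\gamma)$. For a
time-dependent vector field $X$, \eqref{e:mom} yields
\begin{equation}\label{e:corr}
\frac d{dt}\langle j,X\rangle=-\langle\nabla g,X\rangle+\langle S,\nabla X\rangle
+\langle j,\partial_tX\rangle-\gamma\langle j,X\rangle .
\end{equation}

Let $q\sim\mu$ and $Y=q+\sqrt sZ$, with $Z$ an independent standard Gaussian vector. Put
$g_s(y)=\int g\,d\mu^{s,y}$ and $D_s=\E\Var(g(q)\,|\,Y)$. We will bound $\int D_s$ along the scales
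$s_i=R^i/\lambda_+$, for $0\le i\le k$, where $R=\kappa^{1/k}$. The last scale is $s_k=1/\lambda$, and
$\sqrt{s_i}\le\Lambda/2$ for all $i$.

\emph{Step 1: the first scale.} We use the shifted corrector of \cite{DMS,FLL}. Let
$v=(\lambda_++\nabla^*\nabla)^{-1}g$ and $X=\nabla v$, and set
\[
J=\langle\nabla g,X\rangle=\lambda_+\|\nabla v\|^2+\|\nabla^*\nabla v\|^2\le1 .
\]
By Bochner's identity, $\|\nabla X\|^2\le J$. Also $\|X\|^2\le s_0J$, and
$\langle j,\partial_tX\rangle=\langle j,\nabla(\lambda_++\nabla^*\nabla)^{-1}\nabla^*j\rangle\le D$.
So \eqref{e:corr} and the inequality $\sqrt{ab}\le a/4+b$ give
\[
\frac d{dt}\langle j,X\rangle\le-\frac J2+(3+\gamma^2s_0)D,\qquad|\langle j,X\rangle|\le\frac\Lambda2 .
\]
Hence $\int J\le5\Lambda$. Now write $g=\lambda_+v+\nabla^*\nabla v$ and apply \eqref{e:BL} to $v$. This
gives $\sqrt{D_{s_0}}\le\lambda_+\sqrt{\chi s_0}\,\|\nabla v\|+\|\nabla^*\nabla v\|\le2\sqrt{\chi J}$.
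Therefore
\begin{equation}\label{e:base}
\int D_{s_0}\le20\chi\Lambda .
\end{equation}

\emph{Step 2: a static inequality between scales.} Let $s=s_i$, $s'=Rs$ and $G=A+I/s'$. Set
\[
\Phi=G^{-1}\nabla g_s,\qquad J=\E\big[\nabla g_s(Y)\cdot\Phi(Y)\big].
\]
Differentiating $g_s$, before and after the substitution $q\to q+y$, gives two formulas:
\begin{equation}\label{e:grad}
\nabla g_s(Y)=s^{-1}\Cov(g,q\,|\,Y)=\E[\nabla g\,|\,Y]-\Cov(g,\nabla V\,|\,Y).
\end{equation}
By \eqref{e:BL}, for any vector $\theta$ we have $\Var(\theta\cdot q\,|\,Y)\le\chi s|\theta|^2$ and
\[
\Var(\theta\cdot\nabla V\,|\,Y)
\le\chi\,\E\big[\theta\cdot\nabla^2V\,A^{-1}\nabla^2V\,\theta\,\big|\,Y\big]\le\chi\,\theta\cdot A\theta .
\]
Combining these with \eqref{e:grad} and $A\le G$, we get
\begin{equation}\label{e:two}
s\,\E|\nabla g_s(Y)|^2\le\chi D_s,\qquad\E[\nabla g(q)\cdot\Phi(Y)]\ge J-\sqrt{\chi D_sJ}.
\end{equation}
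Let $Y'=Y+\sqrt{s'-s}\,Z'$, with $Z'$ a further independent Gaussian vector. Then
$D_{s'}-D_s=\E\Var(g_s(Y)\,|\,Y')$. Given $Y'$, the position $q$ has law $\mu^{s',Y'}$, and $Y$ is the
sum of $(1-1/R)q+Y'/R$ and an independent centered Gaussian vector of covariance at most $sI$. By
\eqref{e:BL}, the Gaussian Poincar\'e inequality and \eqref{e:two},
\begin{equation}\label{e:static}
D_{s'}\le D_s+\chi J+s\,\E|\nabla g_s(Y)|^2\le(1+\chi)D_s+\chi J .
\end{equation}

\emph{Step 3: the dynamics controls $J$.} Take $X(q)=\E\,\Phi(q+\sqrt sZ)$ in \eqref{e:corr}. Since
$G^{-1}\le s'I$, we have $\|X\|^2\le\E|\Phi(Y)|^2\le s'J$. Gaussian integration by parts gives
$\nabla X=s^{-1/2}\E[\Phi(q+\sqrt sZ)\otimes Z]$. So $\|\nabla X\|^2\le RJ$, by Bessel's inequality.

In the same way, for any vector field $b$ and any function $\psi$,
\[
\E[b(q)\cdot\nabla\psi(Y)]=s^{-1/2}\,\E[(b(q)\cdot Z)\,\psi(Y)]\le s^{-1/2}\|b\|\,\big(\E\psi(Y)^2\big)^{1/2}.
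\]
We apply this twice with $\psi=\partial_tg_s$. First, $\psi(Y)=\E[\nabla^*j\,|\,Y]$, so
$\E\psi(Y)^2=\E[j\cdot\nabla\psi(Y)]$ and hence $\E\psi(Y)^2\le\|j\|^2/s$. Second,
\[
\langle j,\partial_tX\rangle=\E[G^{-1}j\cdot\nabla\psi(Y)]\le R\,\|j\|^2\le RD .
\]
With these bounds and \eqref{e:two}, the identity \eqref{e:corr} gives
\[
\frac d{dt}\langle j,X\rangle\le-J+\sqrt{\chi D_sJ}+\sqrt{2RDJ}+RD+\gamma\sqrt{s'DJ}
\le-\frac J4+\chi D_s+(3R+\gamma^2s')D .
\]
By \eqref{e:two} we have $J\le\chi R$, so $|\langle j,X\rangle|\le\sqrt{s'\chi R}\le\chi R\Lambda$.
Integrating in time, we find $\int J\le4\chi\int D_s+14\chi R\Lambda$. Together with \eqref{e:static},
this shows that
\begin{equation}\label{e:rec}
\int D_{s_{i+1}}+R\Lambda\le15\chi^2\Big(\int D_{s_i}+R\Lambda\Big).
\end{equation}

\emph{Step 4: conclusion.} At $s=s_k=1/\lambda$, the law of $Y$ has Poincar\'e constant at most
$(\chi+1)s$. By the first bound in \eqref{e:two},
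$\|g\|^2=D_s+\Var g_s(Y)\le3\chi^2D_s$. Now \eqref{e:base} and \eqref{e:rec} give
\[
T\,\|f_T\|^2_{L^2(\pi)}\le\int\big(D+\|g\|^2\big)\le64\,\chi^3(15\chi^2)^kR\,\Lambda .
\]
This proves the upper bound. For the last claim, take $k=\lceil\sqrt{\log2\kappa}\,\rceil$.
\end{proof}

\begin{Rem}\label{r:susc}
The variance inequality in \eqref{e:BL} follows from a bound on linear response. Suppose that
$\nabla^2V\ge-A$, and that all the measures proportional to $e^{-\tau q\cdot Aq/2}\mu^{s,\ph}$, with
$\tau\in[0,2]$, have covariance at most $\chi_0(A+M/s)^{-1}$. Then the inequality holds with
$\chi=e^{2\chi_0}$, by the argument of \cite{BB,CE}. Indeed, run stochastic localization from
$\mu^{s,\ph}$ with the matrix $G=A+M/s$. Up to time $2$ the process stays in this family, with covariance
at most $\chi_0G^{-1}$. So the expected variance of a function decreases at most by the factor
$e^{-2\chi_0}$. At time $2$ the Hessian is at least $G$, and the Brascamp--Lieb inequality applies.
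\end{Rem}

\begin{Rem}
For a gradient field with soft bonds and unit masses on a cube of side $L$, take $A=KB$, so that
$\kappa\asymp L^2$. If the susceptibility is bounded in the above sense, uniformly in $L$, then the best
relaxation time is $L^{1+o(1)}$, in any dimension and at any temperature. The dynamical exponent is thus
determined by a static condition. We do not know whether the subpolynomial factor in
Theorem~\ref{t:BL} can be removed in general.
\end{Rem}

\appendix

\section{Functional inequalities and optimal transport}\label{a:facts}

We use the following standard facts. Potentials are smooth, with bounded Hessian.
\begin{description}
\item[{\rm(F1)}] If $U=U_1+U_2$, with $\nabla^2U_1\ge aI$ and $|U_2|\le b$, then the measure proportional
to $e^{-U}$ satisfies LSI$(ae^{-2b})$. The property LSI$(a)$ passes to product measures. It implies the
Poincar\'e inequality with constant $1/a$, Talagrand's inequality $W_2^2\le(2/a)\Ent$, and the bound
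$\E e^{F-\E F}\le e^{\|F\|^2_{\mathrm{Lip}}/(2a)}$. See \cite[Chapters 5 and 9]{BGL}.
\item[{\rm(F2)}] Suppose that, for a measure $e^{-U(Q,y)}$, the marginal of $Q$ and all conditional laws
of $y$ given $Q$ satisfy LSI$(a)$, and that $\|\nabla_Q\nabla_yU\|\le b$. Then the measure satisfies
LSI$(c)$, with $c>0$ depending only on $a$ and $b$ \cite[Theorem 3]{GOVW}.
\item[{\rm(F3)}] Let $\sigma_\infty=e^{-U}$ satisfy LSI$(a)$, and let $\sigma_t$ be the law of the
solution of $dx_t=-\nabla U(x_t)\,dt+\sqrt2\,dW_t$. If $h_t=\Ent(\sigma_t|\sigma_\infty)$ is finite at
$t=0$, then $h_t\le e^{-2at}h_0$ and $W_2^2(\sigma_0,\sigma_t)\le t\,(h_0-h_t)$. The second bound holds
because the squared Wasserstein speed of $\sigma_t$ is at most $-h_t'$ \cite{OV}.
\item[{\rm(F4)}] Let $\varrho$ and $\sigma$ be probability densities with finite second moments, with
$\varrho>0$ everywhere. The optimal map $\cT$ from $\varrho$ to $\sigma$ is the gradient of a finite convex
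function. Its distributional derivative is a nonnegative matrix-valued measure. The density $\nabla\cT$ of
the absolutely continuous part satisfies $\varrho=\sigma(\cT)\det\nabla\cT$ almost everywhere
\cite[Theorems 2.12 and 4.8]{Vil}.
\item[{\rm(F5)}] For the measure $e^{-U}$, let $\nabla^*=-\dv+\nabla U\cdot{}$. Then $C_c^\infty$ is a core
for $\nabla^*\nabla$, and
$\|\nabla^*\nabla u\|^2=\|\nabla^2u\|^2+\langle\nabla u,\nabla^2U\,\nabla u\rangle$
\cite[Chapter 3]{BGL}. Under a Poincar\'e inequality, $\nabla^*\nabla(C_c^\infty)$ is therefore dense in
the centered functions of $L^2$.
\end{description}

\section{Regular solutions}\label{a:reg}

Take $M=I$. We call a solution \emph{regular} if $f_0$ is bounded below by a positive constant and is
bounded together with all its derivatives. Both processes are reversible up to the sign of the momentum,
so
\[
f_t(q,p)=\E\big[f_0(q_t,-p_t)\,\big|\,(q_0,p_0)=(q,-p)\big].
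\]
On bounded time intervals, all derivatives of the random flow with respect to the initial point are bounded
by deterministic constants. Indeed, they solve the usual variational equations, and a resampling only sets
their momentum components to zero. Hence $f_t$ has the same properties as $f_0$, locally uniformly in $t$,
and $\partial_tf_t$ grows at most linearly.

Any density of finite entropy can be approximated by regular ones in $L^1(\pi)$, with convergence of the
entropy. To see this, truncate, mollify, add a small constant and normalize. The semigroup contracts
$L^1(\pi)$ and the entropy is lower semicontinuous. So it suffices to prove $\cE(T)\le\frac12\cE(0)$ for
regular solutions. The same reduction holds in $L^2(\pi)$.

Now assume (H1)--(H3). The density of $(\ph_t,p_t)$ with respect to $\bar\mu\otimes\cG$ is
$\int f_t(q,p)\,\mu^\ph(dq)$. It is bounded above and below. Its gradient in $\ph$ is
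$\Gamma^{-1}\Cov_{\mu^\ph}(q,f_t)$, which is bounded by (H2). For the same reason, the mean of $\mu^\ph$
is Lipschitz in $\ph$. Consequently the fields $u$ and $\Sigma$ in Lemma~\ref{l:acc} are $C^1$ and bounded,
with bounded spatial gradients. Since $\bar V$ has a bounded Hessian, the fields $F$,
$\nabla\log\bar\varrho$ and $a$ grow at most linearly. For $\Gamma=0$ all this is immediate. It follows that
the flow of $u$ is global and represents the solution of the continuity equation, and that the function $w$
in Lemma~\ref{l:acc} is $C^2$. The entropies in \eqref{e:split} are continuous in time by dominated
convergence. The functions $w_0$ and $w_1$ are continuous because $\sqrt{2w_0}$ and $\sqrt{2w_1}$ are
$1$-Lipschitz in $W_2$ as functions of $\varrho_t$ and $\bar\varrho_t$.

Finally we justify the passage to distributions. Let $w_*$ and $b$ be continuous. Suppose that at each $t$,
the function $w_*$ is touched from above by a $C^2$ function $w$ with $w''(t)+\gamma w'(t)\le b(t)$.
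Subtracting a solution of $z''+\gamma z'=b$, we may assume $b=0$. In the variable $x=-e^{-\gamma t}$, the
operator $\partial_t^2+\gamma\partial_t$ is a positive multiple of $\partial_x^2$. So for $\varepsilon>0$
and any affine function $l$, the function $w_*-\varepsilon x^2-l$ has no interior local minimum. Thus $w_*$
is concave in $x$, and $w_*''+\gamma w_*'\le0$ in the sense of distributions.

\end{document}
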